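\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\co}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\mah}{\mathsf m}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{BigThm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
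\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\renewcommand{\theBigThm}{\Alph{BigThm}}

\begin{document}

\title[Endomorphism rings of reductions]{The orders that occur as endomorphism rings of reductions of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a number field, not geometrically isogenous to any of its other Galois conjugates. For almost all discriminants $D$, we show that the arithmetic intersection of $E$ with a cycle of oriented CM points of discriminant $D$ is concentrated at ordinary primes.

It follows that almost every imaginary quadratic order satisfying a local condition is the endomorphism ring of a reduction of $E$. This is a Zsigmondy theorem, outside a set of density zero, for values of Hilbert class polynomials. If $E$ has a rational $\ell$-isogeny, the condition holds for all orders in which $\ell$ splits. If the $3$-torsion of $E$ is rational, it holds for all orders.
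\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The orders attached to an elliptic curve}

Let $E$ be an elliptic curve without complex multiplication over a number field $k\subset\Qbar$, and let $\alpha=j(E)$. If $\fp$ is a prime of good ordinary reduction, then $\End(E_\fp)$ is the imaginary quadratic order $\co_D$ of some discriminant $D<0$, and we say that $D$ \emph{occurs} for $E$. Which discriminants occur?

Let $H_D\in\Z[T]$ be the Hilbert class polynomial of $\co_D$. A prime with $\End(E_\fp)\simeq\co_D$ divides the nonzero number $H_D(\alpha)$, and divides no $H_{D'}(\alpha)$ with $|D'|<|D|$. The question is therefore a modular counterpart of the one answered by Zsigmondy's theorem \cite{Zs}, according to which every large $n$ is the multiplicative order of a given integer $a\ge2$ modulo some prime. The new difficulty is that the prime factors of $H_D(\alpha)$ might all be supersingular.

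Infinitely many fields $\Q(\sqrt D)$ arise from ordinary primes; see Cojocaru-Fouvry-Murty \cite{CFM} for quantitative results over $\Q$. Zarhin \cite{Zar}, prompted by questions of Papikian and Cojocaru, proved that one can prescribe the completions of $\End(E_\fp)$ at finitely many primes. The best count known to us of the discriminants that occur comes from the pigeonhole principle. An ordinary prime of norm at most $X/4$ has $|D|\le X$, and $H_D(\alpha)$ has logarithmic height $O(X^{1/2}\log^2X)$; compare \cite[Lemma 5]{FM}. Hence $\gg X^{1/2}/\log^2X$ discriminants with $|D|\le X$ occur.

We raise this count to a positive proportion for large classes of curves, and to proportion one for some of them. The following is assumed throughout the paper.

\begin{hypothesis}\label{hyp}
The curve $E$ does not have complex multiplication over $\Qbar$. If $\tau:k\to\Qbar$ is any embedding other than the inclusion, then $E^\tau$ is not isogenous to $E$ over $\Qbar$.
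\end{hypothesis}

The second condition is empty when $k=\Q$. In general it forces $k=\Q(\alpha)$. We say that a statement holds for \emph{almost all} $D$ in a set of discriminants if the number of exceptions with $|D|\le X$ is $o(X)$. Our main application, proved in \S\ref{s:orders}, is the following.

\begin{BigThm}\label{bigthm:orders}
\mbox{}
\begin{enumerate}
\item Suppose that, for some $N$, no element of $\Gal(\Qbar/k)$ has trace zero on $E[N]$. For example, suppose that $E[N]\subset E(k)$ for some $N\ge3$. Then almost all discriminants occur for $E$.
\item Suppose that $E$ has a $k$-rational subgroup of prime order $\ell$. Then almost all $D$ with $\left(\frac D\ell\right)=1$ occur for $E$.
\item Suppose that $k=\Q$. Let $\Delta_0$ be the squarefree part of the discriminant of $E$, and let $n$ be the odd part of $|\Delta_0|$. In each of the following cases, almost all $D$ divisible by $n$ and satisfying the given congruence occur for $E$:
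\begin{itemize}
\item[(a)] $\Delta_0>0$, $\Delta_0\equiv1\pmod 4$, and $D\equiv1\pmod4$;
\item[(b)] $\Delta_0<0$, $\Delta_0\equiv3\pmod 4$, and $D\equiv4,8\pmod{16}$;
\item[(c)] $\Delta_0<0$, $\Delta_0\equiv2\pmod 4$, and $D\equiv16\pmod{32}$.
\end{itemize}
\end{enumerate}
\end{BigThm}

Part (1) applies to the plane cubic
\begin{equation}\label{hesse}
x^3+y^3+z^3=3\sqrt{-3}\,xyz
\end{equation}
over $\Q(\sqrt{-3})$. Thus almost every imaginary quadratic order is the endomorphism ring of a reduction of this one curve. Part (3) applies to a positive proportion of all elliptic curves over $\Q$, ordered by height, since it covers every non-CM curve $y^2=x^3+Ax+B$ with $A,B\in\Z$, $B$ odd, and $4A^3+27B^2<0$.

\begin{remark}
Habegger \cite{Hab} proved that $\alpha-\xi$ is a unit for only finitely many singular moduli $\xi$. Charles \cite{Cha} proved that, for any imaginary quadratic field $K$, infinitely many reductions of $E$ admit multiplication by an order of $K$, and Wang \cite{Wan} has quantitative results in this direction. These theorems leave open the possibility that the primes they produce are all supersingular. Other analogies between $H_D(\alpha)$ and values of cyclotomic polynomials are developed by Campagna-Dill \cite{CD}.
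\end{remark}

\begin{remark}
Theorem \ref{bigthm:orders} does not answer the question for every curve. It is a consequence of Theorem \ref{thm:criterion}, which has a local hypothesis on $D$, and we prove nothing about the discriminants that fail this hypothesis. One cannot reduce to case (1) by enlarging $k$, because doing so destroys Hypothesis \ref{hyp}. We also do not prove that the exceptional sets are finite.
\end{remark}

\subsection{Twisted modular curves and oriented CM cycles}\label{ss:intro cycles}

Write $\Gamma_k=\Gal(\Qbar/k)$, and write $a\mapsto\overline a$ for the conjugation on $\co_D$.

\begin{definition}\label{def:oriented}
Let $N\ge1$, and let $\eta:\co_D/N\co_D\to E[N]$ be an isomorphism of groups. Use $\eta$ to make $E[N]$ an $\co_D$-module. We call $\sigma\in\Gamma_k$ \emph{conjugate-linear} if $\sigma(aP)=\overline a\,\sigma(P)$ for all $a\in\co_D$ and $P\in E[N]$. The isomorphism $\eta$ is \emph{oriented} if no element of $\Gamma_k$ is conjugate-linear. We let $\omega_N(D)\in[0,1]$ be the proportion of isomorphisms that are oriented.
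\end{definition}

Fix $N\ge3$, and let $Y$ be the modular curve over $k$ classifying elliptic curves $A$ with a symplectic isomorphism $A[N]\simeq E[N]$. It has a rational point $x=(E,\mathrm{id})$. Those points with $\End(A)\simeq\co_D$ for which the resulting $\co_D$-module structure on $E[N]$ is oriented form a $k$-rational cycle $Z_D$. When $E$ has a rational $\ell$-isogeny, this construction generalizes the classical one of Heegner points on $X_0(\ell)$.

In \S\ref{ss:local intersections} we define local intersection numbers $I_v(D)\ge0$ of $x$ with $Z_D$, one for each place $v$ of $k$. At a prime $\fp$ not dividing a certain fixed integer $M$, the number $I_\fp(D)$ is computed on a smooth integral model of $Y$.

\subsection{The ordinary intersection formula}

Let $\mah(D)$ be the logarithmic Mahler measure of $H_D$. Let $\mathcal P(D)$ be the set of primes $\fp\nmid M$ of degree one at which $E$ is ordinary with $\End(E_\fp)\simeq\co_D$. The technical heart of the paper is the following result, which reappears as Theorem \ref{thm:main}.

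\begin{BigThm}\label{bigthm:intersection}
For every $\epsilon>0$, almost all discriminants $D$ satisfy
\[
\Big|\sum_{\fp\in\mathcal P(D)}I_\fp(D)-[k:\Q]\,\omega_N(D)\,\mah(D)\Big|\le\epsilon\,\mah(D).
\]
\end{BigThm}

If the sum is extended over all places, the formula is a simple statement about heights. We must therefore show that the places outside $\mathcal P(D)$ contribute little. For $|D|\le X$, we divide them into three groups.

The first group consists of the archimedean places and the primes of residue characteristic at most $X\sqrt{\log X}$. These are treated on average over $D$, by counting points in lattices of special endomorphisms.

The second consists of the larger primes of degree one. At a supersingular prime of degree one, an endomorphism of small degree and trace zero must anticommute with Frobenius. The orientation forbids this, and so these primes contribute nothing.

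The third consists of the larger primes of higher degree, and here the orientation is of no help. However, at such a prime a congruence between $\alpha$ and a singular modulus forces an equally strong congruence for a second conjugate of $\alpha$. This produces an isogeny of degree at most $\sqrt X$ between two reductions, and Hypothesis \ref{hyp} lets us bound all such congruences at once.

\begin{remark}
Comparing a growing height with local intersection numbers is the strategy of Charles \cite{Cha}, and bounding local terms on average by lattice point counts is a method of Shankar-Tang \cite{ST} and Shankar-Shankar-Tang-Tayou \cite{SSTT}. The divisibility of Gram determinants in \S\ref{ss:lifting} goes back to Gross-Zagier \cite{GZ} and Kaneko \cite{Kan}. Endomorphisms anticommuting with Frobenius are used by Kaneko [\emph{loc.~cit.}] and Elkies \cite{Elk} in the study of supersingular primes.
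\end{remark}

\subsection{From the intersection formula to endomorphism rings}

If $\omega_N(D)$ is nonzero then it is at least $|\GL_2(\Z/N\Z)|^{-1}$. Theorem \ref{bigthm:intersection} therefore shows that $\mathcal P(D)$ is nonempty for almost all such $D$, and it remains only to exhibit oriented isomorphisms. In parts (1) and (2) of Theorem \ref{bigthm:orders} this is linear algebra. In part (3) we use Serre's observation \cite[\S5.5]{Ser72} that $\sqrt{\Delta_0}$ lies both in $\Q(E[2])$ and in a cyclotomic field.

\subsection{Notation}

We discard the discriminants $-3$ and $-4$. The degree of $H_D$ is $h(D)$, and $\hgt$ is the absolute logarithmic Weil height. As $H_D$ is monic and irreducible, each of its roots has height $\mah(D)/h(D)$. We write $\co_D=\Z[w]$, where $w=(t+\sqrt D)/2$ with $t\in\{0,1\}$.

For each place $v$ of $k$, let $d_v$ be the local degree, and fix an absolute value $|\cdot|_v$ on $\Qbar$ that induces $v$ and extends a standard absolute value of $\Q$. Set
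\[
J_v(D)=d_v\sum_{H_D(\xi)=0}\log^+\frac1{|\alpha-\xi|_v}.
\]
If $v=\fp$ is finite, then $J_\fp(D)=\ord_\fp(H_D(\alpha))\log\Nm(\fp)$ when $\alpha$ is $\fp$-integral, and $J_\fp(D)=0$ otherwise. From \S\ref{s:cycles} on, implied constants may depend on $E$, on $N$, and on the auxiliary choices made there.

\section{Special endomorphisms}\label{s:special}

This section is local. We bound the valuation of a class polynomial by a count of vectors in a decreasing sequence of lattices, and show that these lattices become sparse.

\subsection{Counting lattice points}

The following lemma will serve at both the finite and the infinite places.

\begin{lemma}\label{lem:count}
Let $c>0$ and $q\ge1$. Let $(\Lambda,Q)$ be a positive definite lattice of rank at most $3$, in which any $r\in\{2,3\}$ linearly independent vectors have Gram determinant at least $cq^{r-1}$. If the set $\{y\in\Lambda:Q(y)\le X\}$ is not contained in a line, then $q\ll_cX^2$, and the cardinality of this set is
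\[
\ll_c Xq^{-1/2}+X^{3/2}q^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\mu_1\le\mu_2\le\mu_3$ be the successive minima of $\sqrt Q$, with $\mu_3=\infty$ if the rank is $2$. The cardinality is $\ll\prod_i(1+\sqrt X/\mu_i)$; see \cite{BHW}. By assumption $\mu_2\le\sqrt X$, and so this is
\[
\ll\frac X{\mu_1\mu_2}+\frac{X^{3/2}}{\mu_1\mu_2\mu_3}.
\]
Hadamard's inequality gives $X\ge\mu_1\mu_2\gg_cq^{1/2}$ and $\mu_1\mu_2\mu_3\gg_cq$.
\end{proof}

\subsection{Reductions of CM elliptic curves}\label{ss:reductions}

Fix a prime $p$ and an elliptic curve $E_0$ over $\overline\F_p$, and let $W=W(\overline\F_p)$. The lattice of \emph{special endomorphisms} of $E_0$ is
\[
L=\{\varphi-\overline\varphi:\varphi\in\End(E_0)\}\simeq\End(E_0)/\Z,
\]
where $\overline\varphi$ is the dual isogeny. Its rank is $1$ if $E_0$ is ordinary, and $3$ if $E_0$ is supersingular. It carries the positive definite form $Q(y)=\deg(y)=-y^2$, whose bilinear form is
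\[
\langle y,y'\rangle=-(yy'+y'y)\in\Z.
\]
Call $y\in L$ \emph{primitive away from $p$} if $y\notin\ell L$ for every prime $\ell\ne p$.

\begin{lemma}\label{lem:CM reduction}
Let $A$ be a lift of $E_0$ to the ring of integers of a finite extension of $W[1/p]$. Suppose that all geometric endomorphisms of the generic fiber are defined over this extension, and that they form the ring $\co_D$. Let $y$ be the reduction of $\sqrt D$.
\begin{enumerate}
\item The endomorphism $y$ lies in $L$, is primitive away from $p$, and satisfies $Q(y)=|D|$.
\item If $p\nmid2D$, then $y$ is primitive and determines $j(A)$.
\item If $p\nmid2D$ and $E_0$ is ordinary, then $\End(E_0)=\co_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sqrt D=w-\overline w$, so $y\in L$ and $Q(y)=|D|$. If $y\in\ell L$ with $\ell\ne p$, then $w-a$ reduces to a multiple of $\ell$ for some $a\in\Z$. It therefore kills the \'etale group $A[\ell]$, which gives the contradiction $w-a\in\ell\co_D$. This proves (1).

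Suppose $p\nmid2D$. Then $y\notin pL$, so $y$ is primitive. If $E_0$ is ordinary it follows that $L=\Z y$, which proves (3). Finally, by Grothendieck-Messing theory \cite{Mes}, lifting a deformation of $(E_0,y)$ across a square-zero thickening amounts to lifting its Hodge filtration to a $y$-stable line. The eigenvalues $\pm\sqrt D$ of $y$ are distinct modulo $p$, so there is exactly one such line. Two lifts of $(E_0,y)$ to a common valuation ring thus agree modulo every power of the maximal ideal, and have the same $j$-invariant.
\end{proof}

\subsection{Lifting special endomorphisms}\label{ss:lifting}

Let $\co$ be the ring of integers of an extension of $W[1/p]$ of degree $e$, and let $\varpi$ be a uniformizer. Let $\mathcal E$ be a lift of $E_0$ to $\co$ without complex multiplication. For $n\ge1$, let $L_n\subset L$ be the set of $\varphi-\overline\varphi$ such that $\varphi$ lifts to $\mathcal E\otimes\co/\varpi^n$. This gives lattices
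\[
L=L_1\supset L_2\supset\cdots,
\]
whose intersection is zero by Grothendieck's existence theorem.

\begin{proposition}\label{prop:gram}
Any $r$ linearly independent vectors of $L_n$ have Gram determinant at least $p^{n(r-1)/e}$.
\end{proposition}

\begin{proof}
Each $y\in L_n$ lifts uniquely to $\mathcal E\otimes\co/\varpi^n$, and acts on the Lie algebra by a scalar $\lambda(y)\in\co/\varpi^n$. Thus
\[
\langle y,y'\rangle\equiv-2\lambda(y)\lambda(y')\pmod{\varpi^n}.
\]
A Gram matrix of size $r$ is therefore congruent modulo $\varpi^n$ to a matrix over $\co$ of rank at most one, and its determinant is divisible by $\varpi^{n(r-1)}$. For independent vectors this determinant is a positive integer.
\end{proof}

The next result is a crude form of the calculations of \cite{GZ,Gro}. It has the advantage of requiring no hypothesis on $p$, on $e$, or on the conductor of $\co_D$.

\begin{proposition}\label{prop:valuation}
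Let $S_D$ be the set of $y\in L$ that are primitive away from $p$ and satisfy $Q(y)=|D|$. Then
\[
\ord_\varpi H_D(j(\mathcal E))\le\sum_{n\ge1}|S_D\cap L_n|.
\]
\end{proposition}

\begin{proof}
Let $R=W[[u]]$ be the universal deformation ring of $E_0$, let $j(u)\in R$ be the universal $j$-invariant, and let $u_{\mathcal E}\in\varpi\co$ be the parameter of $\mathcal E$. The endomorphism scheme of an elliptic curve is unramified over the base. Hence for each $y=\varphi-\overline\varphi$ there is an ideal $\mathfrak a_y\subset R$ cutting out the locus to which $\varphi$ lifts. For $y\in S_D$, choose $g_y\in\mathfrak a_y$ whose value at $u_{\mathcal E}$ has the least possible valuation. Then
\begin{equation}\label{lifting length}
\ord_\varpi g_y(u_{\mathcal E})=|\{n\ge1:y\in L_n\}|.
\end{equation}

As $j(u)$ is nonconstant modulo $p$, the series $H_D(j(u))$ is a unit times a distinguished polynomial $G(u)$. The roots of $G$ are simple. Indeed, the roots of $H_D$ are simple and different from $0$ and $1728$, and in characteristic zero the $j$-map of a fine moduli scheme is \'etale away from these two values.

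Each root of $G$ defines a lift of $E_0$ with geometric endomorphism ring $\co_D$. By Lemma \ref{lem:CM reduction}, it is a zero of $g_y$ for some $y\in S_D$. Weierstrass division now shows that $G$ divides $\prod_{y\in S_D}g_y$ in $R$. Evaluate at $u_{\mathcal E}$ and use \eqref{lifting length}.
\end{proof}

\section{Oriented CM cycles}\label{s:cycles}

Here we construct the cycle $Z_D$ and compute its total intersection with the point $x$. The orientation is exploited only once, in Proposition \ref{prop:degree one}.

\subsection{The integral model}

Fix $N\ge3$. Choose a positive multiple $M$ of $6N\,\mathrm{disc}(k)$ such that $E$ extends to an elliptic curve over $\co_k[1/M]$, and such that $\alpha$ and $\alpha-1728$ are units in this ring.

Let $\mathcal Y$ be the $\co_k[1/M]$-scheme classifying pairs $(A,\beta)$, where $A$ is an elliptic curve and $\beta:A[N]\to E[N]$ is an isomorphism preserving Weil pairings. After a finite \'etale base change it becomes a component of the moduli scheme of full level $N$. By \cite{KM} it is therefore a smooth affine curve with geometrically connected fibers, and the map $j:\mathcal Y\to\mathbb A^1$ is finite of degree
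\[
d=\tfrac12|\SL_2(\Z/N\Z)|.
\]
Let $Y$ be its generic fiber, and let $x$ be the section $(E,\mathrm{id})$.

\subsection{The cycle and its degree}

Let $A$ be an elliptic curve over $\Qbar$ with $\End(A)\simeq\co_D$, and let $\beta:A[N]\to E[N]$ be any isomorphism. We say that $(A,\beta)$ is \emph{oriented} if there is no $\sigma\in\Gamma_k$ whose action on $E[N]$ satisfies
\begin{equation}\label{conjugate linear}
\sigma\circ(\beta\varphi\beta^{-1})=(\beta\overline\varphi\beta^{-1})\circ\sigma\quad\text{for all }\varphi\in\End(A).
\end{equation}
The module $A[N]$ is free of rank one over $\co_D/N\co_D$, and after choosing a generator this becomes the condition of Definition \ref{def:oriented}. Let $Z_D\subset Y(\Qbar)$ be the set of oriented pairs in which $\beta$ preserves Weil pairings.

\begin{proposition}\label{prop:degree}
The set $Z_D$ is stable under $\Gamma_k$, and
\[
|Z_D|=\omega_N(D)\,d\,h(D).
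\]
\end{proposition}

\begin{proof}
An element $\gamma\in\Gamma_k$ carries $(A,\beta)$ to $(A^\gamma,\gamma\beta\gamma^{-1})$. This conjugates the operators $\beta\varphi\beta^{-1}$ by $\gamma$, and so does not affect the solvability of \eqref{conjugate linear}.

For $a\in(\Z/N\Z)^\times$, let $Z_D^a$ be the set of isomorphism classes of oriented pairs in which $\beta$ raises the Weil pairing to the power $a$. There are $h(D)$ curves $A$, each with automorphism group $\{\pm1\}$, and so
\[
\sum_a|Z_D^a|=\omega_N(D)\cdot\tfrac12|\GL_2(\Z/N\Z)|\cdot h(D).
\]
Now let $\gamma\in\Gal(\Qbar/\Q)$ act on the $N^{\mathrm{th}}$ roots of unity with exponent $b$. The map $(A,\beta)\mapsto(A^\gamma,\beta\gamma^{-1})$ leaves the operators $\beta\varphi\beta^{-1}$ unchanged, and is a bijection $Z_D^a\to Z_D^{a/b}$. Every $b$ arises, so all the sets $Z_D^a$ have the same size as $Z_D=Z_D^1$.
\end{proof}

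\subsection{Local and global intersection numbers}\label{ss:local intersections}

Choose generators $f_0,\ldots,f_s$ for the ideal of the section $x$ in the coordinate ring of $\mathcal Y$, with $f_0=j-\alpha$. For a place $v$ of $k$ and a point $z\ne x$ of $Y(\Qbar)$, set
\[
\lambda_v(z)=\log^+\frac1{\max_i|f_i(z)|_v},
\]
and define
\[
I_v(D)=d_v\sum_{z\in Z_D}\lambda_v(z).
\]

\begin{lemma}\label{lem:compare}
For every place $v$ we have $0\le I_v(D)\le d\cdot J_v(D)$. If $v$ is a finite place not dividing $M$, then:
\begin{enumerate}
\item for each $(A,\beta)\in Z_D$ with $\lambda_v(A,\beta)>0$, there is an isomorphism between the geometric reductions of $A$ and $E$ at $v$ inducing $\beta$;
\item $I_v(D)\le J_v(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Our choice of $f_0$ gives $\lambda_v(z)\le\log^+|j(z)-\alpha|_v^{-1}$, and at most $d$ points lie above each root of $H_D$. This proves the first claim.

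Suppose that $v\nmid M$ is finite. Singular moduli are integral and $j$ is finite, so each $z\in Z_D$ extends to a point of $\mathcal Y$ over the valuation ring of $|\cdot|_v$. The inequality $\lambda_v(z)>0$ says that $z$ and $x$ have the same reduction, which is (1). The reduction of $E$ has no automorphisms other than $\pm1$, so (1) determines $\beta$ up to sign once $A$ is given. Thus at most one point above each root of $H_D$ contributes, and (2) follows.
\end{proof}

We need two known facts about the size of $\mah(D)$.

\begin{proposition}\label{prop:mahler}
\mbox{}
\begin{enumerate}
\item We have $\mah(D)/h(D)\ge\log|D|-10$.
\item For every $\rho>0$ there is a $\delta>0$ such that, for large $X$, at most $\rho X$ discriminants with $|D|\le X$ satisfy $\mah(D)<\delta X^{1/2}\log X$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[\S4]{BHK}, a singular modulus of discriminant $D$ has height at least $\frac3{\sqrt5}\log|D|-9.79$. This bound rests on the Chowla-Selberg formula, and on work of Colmez \cite{Col} and Nakkajima-Taguchi \cite{NT}. It implies (1).

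For (2), write $D=f^2D_0$ with $D_0$ fundamental. The class number formula gives
\[
h(D)\ge h(D_0)\ge\pi^{-1}|D_0|^{1/2}L(1,\chi_{D_0}).
\]
The upper density of the fundamental discriminants with $L(1,\chi_{D_0})<1/F$ tends to $0$ as $F\to\infty$; see \cite{CE} and \cite[Theorem 1]{GS}. Moreover, only $O(X/F)$ discriminants with $|D|\le X$ have $f>F$ or $|D|<X/F$. Hence, if $F$ is large in terms of $\rho$ and $X$ is large in terms of $F$, all but $\rho X$ of the discriminants with $|D|\le X$ satisfy both $|D|\ge X/F$ and $h(D)\ge\pi^{-1}F^{-5/2}X^{1/2}$. Now apply (1).
\end{proof}

\begin{proposition}\label{prop:global}
As $|D|\to\infty$,
\[
\sum_vI_v(D)=(1+o(1))\,[k:\Q]\,\omega_N(D)\,\mah(D).
\]
\end{proposition}

\begin{proof}
Let $C$ be the smooth compactification of $Y$. Consider the morphisms from $C$ to projective space given by
\[
\phi=(1:f_0:\cdots:f_s),\qquad\phi'=(f_0:\cdots:f_s).
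\]
We have $\log^+(1/a)=\log\max(1,a)-\log a$ for $a>0$, and $Z_D$ is stable under $\Gamma_k$. Therefore
\[
\sum_vI_v(D)=[k:\Q]\sum_{z\in Z_D}\big(\hgt(\phi(z))-\hgt(\phi'(z))\big).
\]

Let $B$ be the least divisor that dominates the polar divisors of all the $f_i$. These functions generate the ideal of $x$ on $Y$, and $f_0$ has a pole at every cusp. It follows that $\phi^*\co(1)=\co(B)$ and $\phi'^*\co(1)=\co(B-x)$. Thus $\hgt\circ\phi-\hgt\circ\phi'$ is a Weil height for a divisor of degree $1$, whereas $\hgt\circ j$ is a Weil height for a divisor of degree $d$. On a curve, the ratio of two such heights tends to $1/d$ as the second tends to infinity \cite[Proposition B.3.5]{HS}.

Every $z\in Z_D$ has $\hgt(j(z))=\mah(D)/h(D)$, which tends to infinity by Proposition \ref{prop:mahler}. The claim now follows from Proposition \ref{prop:degree}.
\end{proof}

\subsection{Large primes of degree one}

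Recall that $\mathcal P(D)$ is the set of ordinary primes $\fp\nmid M$ of degree one with $\End(E_\fp)\simeq\co_D$.

\begin{proposition}\label{prop:degree one}
Let $\fp\nmid M$ be a prime of degree one and residue characteristic $p>4|D|$. If $I_\fp(D)>0$, then $\fp\in\mathcal P(D)$.
\end{proposition}

\begin{proof}
Choose $(A,\beta)\in Z_D$ with $\lambda_\fp(A,\beta)>0$. Let $E_0$ be the geometric reduction of $E$ at $\fp$. By Lemma \ref{lem:compare}, we may identify the reduction of $A$ with $E_0$ compatibly with $\beta$. Let $y\in\End(E_0)$ be the reduction of $\sqrt D$. If $E_0$ is ordinary, then all its endomorphisms are defined over $\F_p$, and we are done by Lemma \ref{lem:CM reduction}.

Suppose that $E_0$ is supersingular, and let $\pi$ be its Frobenius endomorphism over $\F_p$. As $p\ge5$, we have $\overline\pi=-\pi$. Hence $\pi y+y\pi$ is the trace of $\pi y$, and is an integer of absolute value at most
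\[
2\sqrt{\deg(\pi y)}=2\sqrt{p|D|}<p.
\]
It acts as zero on the Lie algebra of $E_0$, because $\pi$ does. It is therefore divisible by $p$, and so vanishes.

This shows that $\pi\varphi=\overline\varphi\pi$ for all $\varphi\in\co_D$. But $\pi$ acts on $E_0[N]=E[N]$ as a Frobenius element $\sigma\in\Gamma_k$, and this element satisfies \eqref{conjugate linear}. This contradicts the assumption that $(A,\beta)$ is oriented.
\end{proof}

\section{Proof of the intersection formula}\label{s:proof}

We now bound the contributions of the places not covered by Proposition \ref{prop:degree one}. By Lemma \ref{lem:compare} it suffices to bound $J_v(D)$, so the level structure plays no role until \S\ref{ss:end}. Throughout, $X$ is large and
\[
P=X\sqrt{\log X}.
\]

\subsection{Archimedean places}

\begin{proposition}\label{prop:archimedean}
Let $v$ be archimedean. There is a set $\mathcal B_v$, containing at most one discriminant, such that
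\[
\sum_{|D|\le X,\ D\notin\mathcal B_v}J_v(D)\ll X^{3/2}.
\]
\end{proposition}

\begin{proof}
Embed $\Qbar$ in $\C$ so as to induce $|\cdot|_v$, and write $\alpha=j(\tau_0)$. As $\alpha\ne0,1728$, the function $j$ has a holomorphic inverse near $\alpha$. Hence there is an $n_0\ge1$ such that, for $n\ge n_0$, any $\xi$ with $|\alpha-\xi|\le2^{-n}$ is $j(\tau)$ for a unique $\tau$ in a fixed small neighborhood of $\tau_0$, and $|\tau-\tau_0|\ll2^{-n}$.

If $\xi$ is a root of $H_D$ with $|D|\le X$, then $a\tau^2+b\tau+c=0$ for a unique primitive $(a,b,c)\in\Z^3$ with $a>0$, and $b^2-4ac=D$. We have
\[
a=\frac{|D|^{1/2}}{2\,\mathrm{Im}(\tau)}\ll X^{1/2},\qquad
|a\tau_0^2+b\tau_0+c|=a\,|\tau_0-\tau|\,|\tau_0-\overline\tau|\ll2^{-n}X^{1/2}.
\]
Thus $\xi$ determines, and is determined by, a primitive vector in
\[
\Omega_n=\{y\in\Z^3:Q_n(y)\le c_0X\},\qquad Q_n(a,b,c)=a^2+4^n|a\tau_0^2+b\tau_0+c|^2,
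\]
for a suitable constant $c_0$.

The form $Q_0$ is positive definite, and $Q_n$ has eigenvalues $1,4^n,4^n$ relative to it. Consequently $r$ independent vectors of $\Z^3$ have Gram determinant $\gg4^{n(r-1)}$ for $Q_n$, and Lemma \ref{lem:count} applies with $q=4^n$. The sets $\Omega_n$ decrease. Let $n_1\ge n_0$ be the first index for which $\Omega_{n_1}$ lies on a line. The primitive vectors of $\Omega_{n_1}$ account for at most one discriminant, which we place in $\mathcal B_v$. The remaining discriminants contribute
\[
\ll\sum_{|D|\le X}n_0\,h(D)+\sum_{n_0\le n<n_1}|\Omega_n|.
\]
The first sum is $O(X^{3/2})$, by counting reduced forms. The second is $\ll\sum_n(2^{-n}X+4^{-n}X^{3/2})\ll X^{3/2}$.
\end{proof}

\subsection{Primes of small residue characteristic}

We first need to know that supersingular primes are sparse when they are ordered by residue characteristic, rather than by norm. The argument is a variant of Serre's \cite{Ser81}.

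\begin{lemma}\label{lem:sparse}
Let $\Sigma$ be the set of rational primes $p\nmid M$ that lie below a supersingular prime of $E$. Then $\Sigma$ has density zero. In particular,
\[
\sum_{p\in\Sigma,\ p\le P}\frac{\log p}p=o(\log X).
\]
\end{lemma}

\begin{proof}
Fix a prime $\ell$. For each embedding $\tau:k\to\Qbar$, let $T_\tau$ be the $\ell$-adic Tate module of $E^\tau$. The group $\Gal(\Qbar/\Q)$ acts on $\bigoplus_\tau T_\tau$, permuting the summands. Let $\mathcal G$ be its image. By Hypothesis \ref{hyp}, the curves $E^\tau$ have no complex multiplication and are pairwise non-isogenous over $\Qbar$. By the theorems of Serre \cite[\S6]{Ser72}, Ribet \cite[\S3]{Rib} and Faltings \cite{Fal}, it follows that $\mathcal G$ contains an open subgroup of $\prod_\tau\SL(T_\tau)$.

Let $\nu=24\cdot[k:\Q]!$, and let $\mathcal G_\tau$ be the closed set of $g\in\mathcal G$ such that $g^\nu$ acts on $T_\tau$ as a scalar. The $24^{\mathrm{th}}$ power of the Frobenius endomorphism of a supersingular curve is an integer. Thus the Frobenius elements at any $p\in\Sigma$ other than $\ell$ lie in $\bigcup_\tau\mathcal G_\tau$. By the Chebotarev density theorem, it suffices to show that each $\mathcal G_\tau$ has Haar measure zero.

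Let $U\subset\mathcal G$ be an open subgroup of $\SL(T_\tau)$, acting trivially on the other summands. Fix $g\in\mathcal G$, and let $f$ be the length of the orbit of $\tau$ under $g$. For $u\in U$, the element $(gu)^f$ acts on $T_\tau$ as $g^fu$. If $gu\in\mathcal G_\tau$, then the ratio of the eigenvalues of $g^fu$ on $T_\tau$ is a $\nu^{\mathrm{th}}$ root of unity. The determinant does not depend on $u$, so the trace lies in a finite set. This confines $u$ to a proper Zariski closed subset of $\SL_2$, which has measure zero in $U$. Integrating over $g$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:small}
There is a set $\mathcal B_{\mathrm{fin}}$ of $o(X)$ discriminants such that
\[
\sum_{|D|\le X,\ D\notin\mathcal B_{\mathrm{fin}}}\ \sum_{p\le P}\ \sum_{\fp\mid p}J_\fp(D)=o(X^{3/2}\log X).
\]
\end{proposition}

\begin{proof}
Fix $\fp\mid p$. We may assume that $\alpha$ is $\fp$-integral, as otherwise $J_\fp(D)=0$. Then $E$ has a model $\mathcal E$ with good reduction over a ring $\co$ as in \S\ref{ss:lifting}, and we may take $e=1$ unless $p\mid M$. In particular $e\ll1$. By Proposition \ref{prop:valuation},
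\begin{equation}\label{J bound}
J_\fp(D)\ll\log p\cdot\sum_{n\ge1}|S_D\cap L_n|.
\end{equation}

Let $\Omega_n=\{y\in L_n:Q(y)\le X\}$. By Proposition \ref{prop:gram}, we may apply Lemma \ref{lem:count} to $L_n$ with $q=p^{n/e}$. Let $n_1$ be the first index for which $\Omega_{n_1}$ lies on a line, and let $\mathcal B_\fp$ be the set of $D$ such that $S_D$ meets $\Omega_{n_1}$. The vectors on a line that are primitive away from $p$ have the form $\pm p^iy_0$ for a single $y_0\in L$, and so
\[
|\mathcal B_\fp|\le1+\frac{\log X}{\log p}.
\]
Let $\mathcal B_{\mathrm{fin}}$ be the union of the $\mathcal B_\fp$ over all $\fp\mid p$ with $p\le P$. Treating the primes $p\le\sqrt X$ separately, we find
\[
|\mathcal B_{\mathrm{fin}}|\ll\sqrt X\log X+\frac P{\log P}=o(X).
\]

If $|D|\le X$ and $D\notin\mathcal B_\fp$, then only the terms with $n<n_1$ contribute to \eqref{J bound}. If the reduction is ordinary there are no such terms, since $L$ has rank one. If it is supersingular, then
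\[
\sum_{|D|\le X,\ D\notin\mathcal B_\fp}J_\fp(D)\ll\log p\sum_{n<n_1}|\Omega_n|\ll\log p\sum_{n\ge1}\Big(\frac X{p^{n/2e}}+\frac{X^{3/2}}{p^{n/e}}\Big).
\]
The finitely many primes dividing $M$ thus contribute $O(X^{3/2})$. The others contribute
\[
\ll X\sum_{p\le P}\frac{\log p}{\sqrt p}+X^{3/2}\sum_{p\in\Sigma,\ p\le P}\frac{\log p}p.
\]
The first term is $\ll X\sqrt P=X^{3/2}(\log X)^{1/4}$. The second is $o(X^{3/2}\log X)$, by Lemma \ref{lem:sparse}.
\end{proof}

\subsection{Large primes of higher degree}

We have no useful bound on the size of the remaining primes, and there may be too many of them to discard one discriminant for each. Instead, we bound the total depth of the congruences that they carry. For a prime $\fp\nmid M$, set
\[
\delta_\fp=d_\fp\cdot\max_\xi\,\log\frac1{|\alpha-\xi|_\fp}\ge0,
\]
where $\xi$ runs over the roots of all $H_D$ with $|D|\le X$.

\begin{lemma}\label{lem:depth}
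The sum of $\delta_\fp$ over all primes $\fp\nmid M$ of degree greater than one is $O(X\log X)$.
\end{lemma}

\begin{proof}
Let $\Phi_m\in\Z[T_1,T_2]$ be the modular polynomial of level $m$, and set
\[
\Theta=\prod_{\alpha'}\ \prod_{m\le\sqrt X}\Phi_m(\alpha,\alpha'),
\]
where $\alpha'$ runs over the conjugates of $\alpha$ over $\Q$ other than $\alpha$. Each factor is integral away from $M$, and $\Theta\in k$. Hypothesis \ref{hyp} implies that $\Theta\ne0$.

The polynomial $\Phi_m$ has degree $\psi(m)=m\prod_{\ell\mid m}(1+\ell^{-1})$ in each variable. By a theorem of Cohen \cite{Coh}, the logarithm of its largest coefficient is $O(\psi(m)\log2m)$. Therefore
\[
\hgt(\Theta)\ll\sum_{m\le\sqrt X}\psi(m)\log2m\ll X\log X.
\]

Let $\fp\nmid M$ have degree greater than one. As $k=\Q(\alpha)$, we have $\Q_p(\alpha)=k_\fp\ne\Q_p$. Thus there is a $\sigma\in\Gal(\Qbar/\Q)$ that preserves $|\cdot|_\fp$ and moves $\alpha$. Let $\xi$ be a root of $H_D$ with $|D|\le X$. Then $\sigma\xi$ is also a root. The corresponding curves differ by an ideal class of $\co_D$, and by reduction theory this class contains a primitive ideal of norm $m\le\sqrt X$. Hence $\Phi_m(\xi,\sigma\xi)=0$. All four of $\alpha,\sigma\alpha,\xi,\sigma\xi$ are integral for $|\cdot|_\fp$, and so
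\[
|\Theta|_\fp\le|\Phi_m(\alpha,\sigma\alpha)|_\fp\le\max\big(|\alpha-\xi|_\fp,|\sigma\alpha-\sigma\xi|_\fp\big)=|\alpha-\xi|_\fp.
\]
This gives $\delta_\fp\le d_\fp\log^+|\Theta^{-1}|_\fp$. The sum of the right hand side over all places is $[k:\Q]\,\hgt(\Theta)$.
\end{proof}

\begin{proposition}\label{prop:higher}
Let $\mathcal R$ be the set of primes of $k$ of degree greater than one and residue characteristic greater than $P$. Then
\[
\sum_{|D|\le X}\ \sum_{\fp\in\mathcal R}J_\fp(D)\ll X^{3/2}(\log X)^{3/4}.
\]
\end{proposition}

\begin{proof}
Let $\fp\in\mathcal R$ have residue characteristic $p$. As $X$ is large, $p$ divides neither $M$ nor any $D$ with $|D|\le X$. Let $L$ be the lattice of special endomorphisms of the geometric reduction $E_0$ of $E$ at $\fp$.

Suppose that $\xi$ is a root of $H_D$, with $|D|\le X$ and $|\alpha-\xi|_\fp<1$. Then $\xi$ is the $j$-invariant of a CM lift of $E_0$. Lemma \ref{lem:CM reduction} attaches to this lift a primitive $y\in L$ with $Q(y)\le X$, and $y$ determines $\xi$. A line contains at most two primitive vectors. Hence, by Lemma \ref{lem:count} and Proposition \ref{prop:gram}, the number of such $\xi$ is
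\[
\ll1+\frac X{\sqrt p}+\frac{X^{3/2}}p\ll\frac X{\sqrt P}.
\]
Each contributes at most $\delta_\fp$ to $\sum_DJ_\fp(D)$. By Lemma \ref{lem:depth}, the total is $\ll X^2P^{-1/2}\log X=X^{3/2}(\log X)^{3/4}$.
\end{proof}

\subsection{Completion of the proof}\label{ss:end}

\begin{theorem}\label{thm:main}
Fix $N\ge3$ and $\epsilon>0$. For almost all discriminants $D$,
\[
\Big|\sum_{\fp\in\mathcal P(D)}I_\fp(D)-[k:\Q]\,\omega_N(D)\,\mah(D)\Big|\le\epsilon\,\mah(D).
\]
\end{theorem}

\begin{proof}
Let $I^*(D)=\sum_{v\notin\mathcal P(D)}I_v(D)$. By Proposition \ref{prop:global}, it suffices to show that $I^*(D)\le\frac\epsilon2\mah(D)$ for almost all $D$.

Take $X$ so large that $P>\max(4X,M)$, and suppose $|D|\le X$. By Proposition \ref{prop:degree one}, a place that contributes to $I^*(D)$ is archimedean, or has residue characteristic at most $P$, or lies in $\mathcal R$. Let $\mathcal B$ be the union of $\mathcal B_{\mathrm{fin}}$ with the sets $\mathcal B_v$ for archimedean $v$, so that $|\mathcal B|=o(X)$. Lemma \ref{lem:compare} and Propositions \ref{prop:archimedean}, \ref{prop:small} and \ref{prop:higher} give
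\[
\sum_{|D|\le X,\ D\notin\mathcal B}I^*(D)=o(X^{3/2}\log X).
\]

Given $\rho>0$, choose $\delta$ as in Proposition \ref{prop:mahler}. The terms of the last sum are nonnegative, so only $o(X)$ of them exceed $\frac\epsilon2\delta X^{1/2}\log X$. It follows that at most $(\rho+o(1))X$ discriminants with $|D|\le X$ have $I^*(D)>\frac\epsilon2\mah(D)$. As $\rho$ is arbitrary, the theorem follows.
\end{proof}

\section{Endomorphism rings and primitive divisors}\label{s:orders}

In this last section we extract from Theorem \ref{thm:main} a general criterion for discriminants to occur, and verify it in the cases listed in Theorem \ref{bigthm:orders}.

\subsection{The general criterion}

The ring $\co_D/N\co_D$ and its conjugation are determined by the relations $w^2=tw+(D-t)/4$ and $\overline w=t-w$. Thus $\omega_N(D)$ depends only on $D$ modulo $4N$.

\begin{theorem}\label{thm:criterion}
Fix $N\ge1$. For almost all $D$ with $\omega_N(D)>0$, there is a prime $\fp$ of degree one at which $E$ has good ordinary reduction and $\End(E_\fp)\simeq\co_D$.
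\end{theorem}

\begin{proof}
Any isomorphism $\co_D/N\co_D\to E[N]$ lifts to level $3N$, and a lift of an oriented isomorphism is oriented. We may therefore assume that $N\ge3$. Apply Theorem \ref{thm:main} with $\epsilon<|\GL_2(\Z/N\Z)|^{-1}$. For almost all $D$ with $\omega_N(D)>0$ the sum over $\mathcal P(D)$ is positive, and so $\mathcal P(D)$ is nonempty.
\end{proof}

Call a prime $\fp\nmid M$ a \emph{primitive divisor} of $H_D(\alpha)$ if it divides $H_D(\alpha)$, but divides no $H_{D'}(\alpha)$ with $|D'|<|D|$.

\begin{corollary}\label{cor:zsigmondy}
Fix $N\ge3$ and $\epsilon>0$. For almost all $D$ with $\omega_N(D)>0$, the number $H_D(\alpha)$ has a primitive divisor. More precisely, for almost all $D$,
\[
\sum_{\fp\text{ primitive}}\ord_\fp(H_D(\alpha))\log\Nm(\fp)\ge\big([k:\Q]\,\omega_N(D)-\epsilon\big)\,\mah(D).
\]
\end{corollary}

\begin{proof}
If $\fp\in\mathcal P(D)$ divides $H_{D'}(\alpha)$, then $\co_{D'}$ embeds in $\End(E_\fp)\simeq\co_D$, and so $|D'|\ge|D|$. Thus every $\fp\in\mathcal P(D)$ dividing $H_D(\alpha)$ is primitive. Now combine Theorem \ref{thm:main} with the inequality $I_\fp(D)\le J_\fp(D)$ of Lemma \ref{lem:compare}.
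\end{proof}

\subsection{Oriented isomorphisms}

Fix an isomorphism $\eta:\co_D/N\co_D\to E[N]$. A conjugate-linear $\sigma\in\Gamma_k$ corresponds under $\eta$ to a map
\begin{equation}\label{reflection}
b\mapsto u\overline b,\qquad u\in(\co_D/N\co_D)^\times.
\end{equation}
Computing in the basis $1,w$ shows that this map has trace $0$ and determinant $-\Nm(u)$.

\begin{proof}[Proof of Theorem \ref{bigthm:orders}]
By Theorem \ref{thm:criterion}, it suffices in each case to find one $N$ with $\omega_N(D)>0$ for all the discriminants in question.

In case (1), no element of $\Gamma_k$ can act as \eqref{reflection}, so $\omega_N(D)=1$ for every $D$.

In case (2), take $N=\ell$. Then $\co_D/\ell\co_D=\F_\ell\times\F_\ell$, and \eqref{reflection} interchanges the two factors. Any $\eta$ that carries the first factor to the rational subgroup is therefore oriented.

In case (3), take $N=8n$. Let $\chi$ be the Dirichlet character of $\Q(\sqrt{\Delta_0})$, viewed as a character modulo $N$, and let $\sgn(\sigma)$ be the sign of the permutation of $E[2]\smallsetminus\{0\}$ induced by $\sigma$. Computing the action of $\sigma$ on $\sqrt{\Delta_0}$ in two ways gives
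\begin{equation}\label{entangle}
\sgn(\sigma)=\chi\big(\det(\sigma|_{E[N]})\big).
\end{equation}
Suppose that $\sigma$ acts as \eqref{reflection}. Factor $\chi=\chi_2\prod_{\ell\mid n}\left(\frac\cdot\ell\right)$, where $\chi_2$ has conductor $1$, $4$, $8$ in cases (a), (b), (c), respectively. Every prime $\ell\mid n$ divides $D$, so $\Nm(u)$ is a square modulo $\ell$. Hence \eqref{entangle} becomes
\begin{equation}\label{entangle two}
\sgn(\sigma)=\chi(-1)\,\chi_2(\Nm(u)),
\end{equation}
and $\chi(-1)$ is the sign of $\Delta_0$.

In case (a) the right hand side of \eqref{entangle two} is $1$. The ring $\co_D/2\co_D$ is $\F_4$ or $\F_2\times\F_2$. On its nonzero elements, conjugation acts as a transposition and multiplication by $u$ has order dividing $3$. Thus $\sgn(\sigma)=-1$, a contradiction.

In cases (b) and (c), write $D=-4m$ and $u=a+b\sqrt{-m}$. Conjugation is trivial modulo $2$. Multiplication by $u$ is trivial modulo $2$ if $b$ is even, and is a transposition if $b$ is odd. Thus $\sgn(\sigma)=(-1)^b$. In case (b) we have $m\equiv2,3\pmod4$, so the odd number $a^2+mb^2$ is congruent to $(-1)^b$ modulo $4$. In case (c) we have $m\equiv4\pmod8$, so $a^2+mb^2$ is congruent to $1$ or $5$ modulo $8$, according as $b$ is even or odd. In both cases $\chi_2(\Nm(u))=(-1)^b$ and $\chi(-1)=-1$, which contradicts \eqref{entangle two}.

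We conclude that $\omega_N(D)=1$ in each of the cases (a), (b) and (c).
\end{proof}

\begin{example}
Let $k=\Q(\sqrt{-3})$, and let $E$ be the cubic \eqref{hesse} with origin $(1:-1:0)$. Its nine flexes are the solutions of $xyz=x^3+y^3+z^3=0$, and so $E[3]\subset E(k)$. Writing $c=(\sqrt{-3})^3$, we have
\[
j(E)=\frac{27\,c\,(c+8)^3}{(c-1)^3}.
\]
The norm of $c-1$ is $28$. Hence exactly one prime $\mathfrak q$ above $7$ divides $c-1$, and it does not divide the numerator. Thus $j(E)$ is not integral at $\mathfrak q$, while the conjugate of $j(E)$ is. It follows that $E$ has no complex multiplication, and that it is not isogenous to its conjugate. Hypothesis \ref{hyp} holds, and almost all discriminants occur for $E$.
\end{example}

\end{document}
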